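# Exponential Bounds for the Degrees of Varieties with Non-Negative Cotangent Bundles

Claude

*Autonomous unpublished manuscript*

## Introduction.

In this note we show that the least degree of an embedded $n$-dimensional projective manifold with nef cotangent bundle grows exponentially in $n$, and no faster.

Following Ein, Ilic and Lazarsfeld [EIL], we consider smooth irreducible complex projective varieties $X$ with the property

**(NCB).** *The cotangent bundle $\Omega^1_X$ is nef.*

This means that $\mathcal O(1)$ has non-negative degree on every curve in the bundle $\mathbf P(\Omega^1_X)$ of tangent lines to $X$. Submanifolds of abelian varieties and compact ball quotients are the standard examples. The main theorem of [EIL] says that under (NCB) every finite surjective map $X\to\mathbf P^n$, and hence every projective embedding of $X$, has degree at least $2^{[\sqrt n]}$. Its authors expected an exponential or even factorial bound. We know of no later improvement.

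Our first result gives an exponential bound.

**Theorem 1.** *Let $X$ be a smooth projective variety of dimension $n\ge1$ satisfying (NCB). Let $f:X\to\mathbf P^n$ be finite and surjective, and put $L=f^*\mathcal O(1)$. If $m\geq 1$ is an integer such that $|mL|$ separates tangent vectors, then*
$$\deg(f)\ \ge\ \sum_{i=0}^n\binom{n+1}{i}\binom ni m^{-i}\ \ge\ \frac1{n+1}\Big(1+\frac1{\sqrt m}\Big)^{2n}.$$
*In particular, every projective embedding of $X$ has degree at least*
$$\binom{2n+1}{n}\ \ge\ \frac{4^n}{\sqrt{n+1}}.$$

Plane cubics and the Horrocks–Mumford abelian surfaces attain the bound $\binom{2n+1}{n}$.

Abelian varieties have degree divisible by $n!$, which makes a factorial bound look plausible. Our second result shows that no such bound holds, either for coverings or for embeddings.

**Theorem 2.** *Let $n\ge1$.*

(a) *There is a smooth projective $n$-fold satisfying (NCB) with a finite map onto $\mathbf P^n$ of degree $2^{2n-1}$.*

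(b) *If $c\ge57n$, the intersection of $c$ general quadrics in $\mathbf P^{n+c}$ has ample cotangent bundle.*

Write $e(n)$ for the least degree of an embedding of an $n$-fold satisfying (NCB), and $b(n)$ for the least degree of a finite map from such an $n$-fold onto $\mathbf P^n$. Together with [EIL], the two theorems give
$$\binom{2n+1}{n}\le e(n)\le 2^{57n},\qquad 2^{[\sqrt n]}\le b(n)\le 2^{2n-1}.$$
Thus $\log e(n)$ has exact order $n$. For coverings we fall short of the full statement. Theorem 1 is exponential for each fixed $m$, and it improves on [EIL] for large $n$ whenever $m\le 8n$. But we do not obtain an exponential bound independent of $m$.

The proof in [EIL] finds a single point of large local degree. Ours instead counts the double points of an auxiliary map into the total space of a vector bundle on $\mathbf P^n$. For $m=1$ this is the computation that Van de Ven [V] made for abelian varieties, combined with the positivity of Segre classes. Positivity of $\Omega^1_X$ was used as an obstruction to embeddings by Schneider [S].

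The coverings in Theorem 2(a) are modelled on the special subvarieties of Prym varieties [Be]. Part (b) follows the plan of Coskun and Riedl [CR], who treated equations of degree at least $3$ in codimension quadratic in $n$ and raised the case of quadrics. One first proves bigness, as in Brotbek [Br], and then removes the base locus by the technique of Riedl and Yang [RY]. We obtain bigness by averaging Demailly's Morse integral over random quadrics. The curvature of complete intersections of large degree has been studied by Mohsen [M] and, with the same kind of averaging, by Ancona and Gayet [AG].

Theorem 1 is proved in §1 and Theorem 2 in §2. Some complements are collected in §3.

## §1. Proof of Theorem 1.

Let $f:X\to\mathbf P^n$ be finite and surjective of degree $d$, with $X$ smooth. Put $L=f^*\mathcal O(1)$ and $h=c_1(L)$. The *ramification locus* of a morphism is the set where its derivative is not injective. We will work under the following condition, for integers $m\ge1$ and $1\le j\le n$:

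$(*)$ *The ramification locus of the map defined by $|mL|$ has dimension $<n-j$.*

For $j=n$ this says that the locus is empty, which is the hypothesis of Theorem 1.

Sections $u_1,\dots,u_j$ of $mL$ lift $f$ to a map $\psi$ from $X$ to the total space of $\mathcal O_{\mathbf P^n}(m)^{\oplus j}$.

**Lemma 1.1.** *If $(*)$ holds and the $u_i$ are general, then the ramification locus of $\psi$ has dimension $<n-j$.*

*Proof.* Let $S_i\subset X$ be the locus where $\dim\ker df\ge i$. The restriction of $f$ to a component of $S_i$ is finite, hence generically an immersion. Therefore $\dim S_i\le n-i$. It follows that the set $\Lambda\subset\mathbf P(\Omega^1_X)$ of tangent lines killed by $df$ has dimension at most $n-1$.

Trivialize $mL$ locally by a section pulled back from $\mathbf P^n$. The derivative of $u\in H^0(X,mL)$ along a line in $\Lambda$ is then independent of the trivialization. It defines a section $du$ of $\mathcal O(1)\otimes mL$ on $\Lambda$. The base locus of these sections lies over the ramification locus of $|mL|$. Away from the base locus, $j$ general ones cut out a set of dimension at most $n-1-j$. The ramification locus of $\psi$ is the image in $X$ of the common zeros of $du_1,\dots,du_j$, and the Lemma follows. ∎

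Let $\xi=c_1(\mathcal O(1))$ on $\mathbf P(\Omega^1_X)$, and put
$$\sigma_k=\int_{\mathbf P(\Omega^1_X)}\xi^{\,n-1+k}h^{n-k}=\int_X\big\{c(TX)^{-1}\big\}_k\,h^{n-k}.$$
Thus $\sigma_0=d$ and $\sigma_1=K_X\cdot h^{n-1}$. Under (NCB), each $\sigma_k$ is an intersection number of nef classes, so $\sigma_k\ge0$.

**Lemma 1.2.** *Assume $(*)$, and write $(1+t)^{n+1}(1+mt)^j=\sum a_it^i$. Then*
$$m^jd^2\ \ge\ \sum_{k=0}^j a_{j-k}\,\sigma_k .$$

*Proof.* Choose $\psi$ as in Lemma 1.1, and let $Y$ be the inverse image under $f$ of a general linear subspace $\mathbf P^j\subset\mathbf P^n$. Then $Y$ is smooth and irreducible of dimension $j$, and it misses the ramification locus of $\psi$. So $\psi$ restricts to an unramified map
$$\psi:Y\longrightarrow W,$$
where $W$ is the total space of $\mathcal O_{\mathbf P^j}(m)^{\oplus j}$. Note that $\dim W=2j$.

We intersect $\psi\times\psi$ with the diagonal of $W$. The result is a zero-cycle class on the projective scheme $Y\times_WY$. Its degree is the self-intersection number of $\psi_*[Y]$ in the projective completion of $W$. Scaling the $u_i$ to zero shows that $\psi_*[Y]$ is rationally equivalent to $d$ times the zero section, which has self-intersection $m^j$. Hence the degree is $m^jd^2$.

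This number is a sum of contributions from the connected components of $Y\times_WY$. The variety $W$ is homogeneous under $H^0(\mathbf P^j,\mathcal O(m))^{\oplus j}\rtimes GL_{j+1}$, so $TW$ is globally generated. Each contribution is obtained by intersecting a cone in the pull-back of $TW$ with the zero section. It is therefore non-negative [F, Theorem 12.1(a)].

Since $\psi$ is unramified, the diagonal of $Y$ is an open and closed subscheme of $Y\times_WY$. By the excess intersection formula [F, Proposition 9.1.1], its contribution is
$$\int_Y\big\{c(\psi^*TW)\,c(TY)^{-1}\big\}_j .$$
Now $c(\psi^*TW)=(1+h)^{j+1}(1+mh)^j$ and $c(TY)^{-1}=(1+h)^{n-j}c(TX)^{-1}|_Y$. So this integral equals $\sum_k a_{j-k}\sigma_k$. ∎

*Proof of Theorem 1.* Assume (NCB) and $(*)$. In Lemma 1.2 we may discard the terms with $k>0$, which are non-negative. Dividing by $m^jd$ gives
$$d\ \ge\ \frac{a_j}{m^j}=\sum_{i=0}^j\binom{n+1}i\binom ji m^{-i}.\tag{1.3}$$
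The case $j=n$ is the first inequality of the Theorem. The second follows from Cauchy–Schwarz:
$$(n+1)\sum_{i=0}^n\binom ni^2m^{-i}\ \ge\ \Big(\sum_{i=0}^n\binom ni m^{-i/2}\Big)^2=\big(1+m^{-1/2}\big)^{2n}.$$

If $X\subset\mathbf P^r$, take for $f$ a general linear projection. Then $d=\deg X$ and $m=1$ is allowed, so (1.3) reads $d\ge\binom{2n+1}n$. Finally, $\binom{2n+1}{n}=\frac12\binom{2n+2}{n+1}\ge 4^n/\sqrt{n+1}$. ∎

## §2. Proof of Theorem 2.

We begin with the coverings. The idea is to make the holomorphic one-forms detect all but finitely many tangent directions.

*Proof of Theorem 2(a).* Put $e=2n-1$, and let $\pi:C\to\mathbf P^1$ be a hyperelliptic curve of genus $g>e$. The induced map
$$q:\operatorname{Sym}^eC\longrightarrow\operatorname{Sym}^e\mathbf P^1=\mathbf P^e$$
is finite and flat of degree $2^e$. We view $\mathbf P^e$ as the space of binary forms of degree $e$. Let $V\subset\mathbf P^e$ be a general linear subspace of dimension $n$, and set $X=q^{-1}(V)$. By Bertini's theorem $X$ is smooth and irreducible, and $X\to V$ has degree $2^{2n-1}$.

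The one-forms pulled back by the Abel–Jacobi map $\alpha$ give sections of $\mathcal O(1)$ on $\mathbf P(\Omega^1_X)$. Their base locus consists of the tangent lines to $X$ killed by $d\alpha$. A line bundle with finite base locus is nef, so it suffices to show that there are only finitely many such lines.

We use two classical facts [ACGH, Chapters I and IV]. First, the kernel of $d\alpha$ at a divisor $D$ is the tangent space to $|D|$. Second, since $C$ is hyperelliptic and $e\le g$, we have
$$|D|=\pi^*|\mathcal O_{\mathbf P^1}(r)|+D_0,$$
where $r=\dim|D|$ and $D_0$ is effective of degree $e-2r$.

A tangent line killed by $d\alpha$ is therefore tangent at $t=0$ to a pencil
$$\pi^*\operatorname{div}(a+tb)+D_0,$$
where $a,b$ are linearly independent binary forms of some degree $r\ge1$. For given $r$, the data consisting of $[a]$, $[b \bmod a]$ and $D_0$ vary in a family of dimension
$$r+(r-1)+(e-2r)=2n-2.$$

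Let $w$ be a binary form with divisor $\pi_*D_0$. The map $q$ sends the pencil to the curve $t\mapsto[(a+tb)^2w]$. Its derivative at $t=0$ is non-zero, and its tangent line there is spanned by $a^2w$ and $abw$. If the pencil is tangent to $X$, this line lies in $V$. Containing a given line imposes $2(e-n)=2n-2$ conditions on $V$. Hence for general $V$ only finitely many of the data occur. ∎

The proof of (b) takes three lemmas. For a Hermitian matrix $M$, define
$$\varphi(M)=\begin{cases}\det M&\text{if $M$ has at most one negative eigenvalue,}\\ 0&\text{otherwise.}\end{cases}$$
This function is continuous, and $\varphi(P^*MP)=|\det P|^2\varphi(M)$ for invertible $P$. We write $\mathbf E$ for expectation.

**Lemma 2.1.** *Let $p\geq1$ and $c\ge19p$. Let $\Pi$ be the orthogonal projection onto a uniformly distributed $2p$-dimensional subspace of $\mathbf C^{c+2p}$. Let $Z$ be the compression of $\Pi$ to a fixed $p$-dimensional subspace. Then $\mathbf E\,\varphi(I-2Z)>0$.*

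*Proof.* The eigenvalues of $Z$ lie in $[0,1]$. Let $\lambda$ be the largest, and $u_0$ a corresponding unit eigenvector.

For a fixed unit vector $u\in\mathbf C^p$, the variable $\langle Zu,u\rangle=|\Pi u|^2$ has the Beta distribution with parameters $(2p,c)$. Its $k$-th moment is $\prod_{i=2p}^{2p+k-1}\frac{i}{c+i}$. On the other hand $\langle Zu,u\rangle\ge\lambda|\langle u,u_0\rangle|^2$, and the mean of $|\langle u,u_0\rangle|^{2k}$ over the unit sphere is $\binom{p+k-1}{k}^{-1}$. Taking $k=3p$, we find
$$\mathbf E\,\lambda^{3p}\ \le\ \binom{4p-1}{3p}\prod_{i=2p}^{5p-1}\frac{i}{c+i}\ \le\ \frac14\Big(\frac{256}{27}\Big)^p\Big(\frac7{45}\Big)^{3p}.$$
Here we used $\binom{4p-1}{3p}=\frac14\binom{4p}p$ and the arithmetic–geometric mean inequality. By concavity, the mean of the fractions $i/(c+i)$ is at most $3.5p/(c+3.5p)\le7/45$. Since $256\cdot7^3<45^3$, we obtain $\mathbf E\,(3\lambda)^{3p}<\frac14$.

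Now $\varphi(I-2Z)$ is at least $3^{-p}$ if $\lambda\le\frac13$, at least $0$ if $\lambda\le\frac12$, and at least $-1$ in any case. In each of the three ranges of $\lambda$ it follows that
$$\varphi(I-2Z)\ \ge\ 3^{-p}\big(1-2(3\lambda)^{3p}\big).$$
The right side has positive expectation. ∎

Fix $c$, and let $Q_N$ be the vector space of $c$-tuples of quadratic forms in $x_0,\dots,x_N$. For $F\in Q_N$, let $X_F\subset\mathbf P^N$ be its zero scheme. We write $\xi$ and $h$ for the tautological and hyperplane classes on $\mathbf P(\Omega^1_{\mathbf P^N})$, and for their restrictions to subvarieties.

We will use the following case of Demailly's holomorphic Morse inequalities [D]. Let $\theta$ be the curvature form of a Hermitian line bundle on a compact complex manifold of dimension $k$. If the integral of $\theta^k$ over the locus where $\theta$ has at most one negative eigenvalue is positive, then the line bundle is big.

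**Lemma 2.2.** *Let $c\ge19p$ and $N=p+c$. There is a rational number $\epsilon>0$ such that $\xi-\epsilon h$ is big on $\mathbf P(\Omega^1_{X_F})$ for a set of $F\in Q_N$ of positive measure.*

*Proof.* Give $Q_N$ the unitarily invariant Gaussian measure. For this measure, the coefficients of the monomials $x_i^2$ and $\sqrt2\,x_ix_k$ $(i<k)$ are independent standard complex Gaussians. Almost every $X_F$ is smooth of dimension $p$. We equip it with the Fubini–Study metric, normalized by the potential $\log(1+|z|^2)$.

Consider a point $(x,[v])$ of $\mathbf P(\Omega^1_{X_F})$, with $|v|=1$. The curvature of $\xi$ there is the direct sum of a positive form on the fibre and a horizontal form $\Theta$. By the Gauss equation,
$$\Theta(u)=|\mathrm{II}(u,v)|^2-|u|^2-|\langle u,v\rangle|^2\qquad(u\in T_xX_F),$$
where $\mathrm{II}$ is the second fundamental form. Up to a positive constant, the Morse integral of $\xi-\epsilon h$ is therefore
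$$J_\epsilon(F)=\int_{x\in X_F}\int_{[v]}\varphi(\Theta-\epsilon I).$$
It suffices to find a rational $\epsilon>0$ with $\mathbf E\,J_\epsilon>0$.

By unitary invariance we may compute at $x=[1:0:\dots:0]$. Conditioned on $F(x)=0$, we have
$$F(1,z)=\sqrt2\,Az+\beta(z,z).$$
Here $A$ is a standard Gaussian $c\times N$ matrix, and $\beta$ is an independent, unitarily invariant Gaussian symmetric bilinear map. The tangent space of $X_F$ at $x$ is $\ker A$.

The tangent space to the incidence variety $\{(F,x):F(x)=0\}$ is defined by $\dot F(x)+\sqrt2A\dot z=0$. The ratio of the Jacobians of its two projections is thus $\det(2AA^*)$. The coarea formula gives
$$\mathbf E\,J_\epsilon=C\cdot\mathbf E\big[\det(AA^*)\,\varphi(\Theta-\epsilon I)\big],\tag{2.3}$$
where $C>0$ is independent of $\epsilon$, and $v$ is a random unit vector of $\ker A$ chosen independently of $\beta$. Integrability is checked below.

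Complete $v=u_1$ to an orthonormal basis $u_1,\dots,u_p$ of $\ker A$. Let $G$ be the $c\times p$ matrix with columns
$$\beta(v,v),\ \ \sqrt2\,\beta(u_2,v),\ \dots,\ \sqrt2\,\beta(u_p,v).$$
It is a standard Gaussian matrix, independent of $A$. The vector $\mathrm{II}(u,v)$ is orthogonal to $\ker A$ and satisfies $A\,\mathrm{II}(u,v)=-\sqrt2\,\beta(u,v)$. Hence, in this basis,
$$\Theta=D(T-I)D,\qquad T=G^*(AA^*)^{-1}G,\qquad D=\operatorname{diag}(\sqrt2,1,\dots,1).$$

Let $M=(A\;\;G)$, a standard Gaussian matrix of size $c\times(c+2p)$. Then
$$\det(MM^*)=\det(AA^*)\det(I+T).$$
For $0\le\epsilon\le1$ we have $|\det(\Theta-\epsilon I)|\le2\det(T+2I)$. So the integrand in (2.3) is bounded in absolute value by $2^{p+1}\det(MM^*)$, which is integrable. By dominated convergence $\mathbf E\,J_\epsilon$ is continuous in $\epsilon$, and we may take $\epsilon=0$.

Put
$$Z=(I+T)^{-1}=I-G^*(MM^*)^{-1}G.$$
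This is the compression, to the last $p$ coordinates, of the orthogonal projection onto $\ker M$. Since $T-I=Z^{-1/2}(I-2Z)Z^{-1/2}$, we have
$$\det(AA^*)\,\varphi(\Theta)=2\det(MM^*)\,\varphi(I-2Z).$$
The law of $M$ is invariant under right multiplication by unitary matrices. Hence $\ker M$ is uniformly distributed and independent of $MM^*$. Lemma 2.1 now gives $\mathbf E\,J_0>0$. ∎

It remains to pass from bigness in dimension $3n$ to nefness in dimension $n$. Fix $c$ and $\epsilon$. Call an irreducible curve $\Gamma\subset\mathbf P(\Omega^1_{\mathbf P^N})$ *negative* if $(\xi-\epsilon h)\cdot\Gamma<0$.

We regard the points of $\mathbf P(\Omega^1_{\mathbf P^N})$ as pairs $(x,\ell)$, with $x$ a point on a line $\ell$. For any $F\in Q_N$, let $Y_F$ be the set of pairs such that $F|_\ell$ vanishes to order at least $2$ at $x$. For general $F$ we have $Y_F=\mathbf P(\Omega^1_{X_F})$.

Let $y_0=([e_0],\langle e_0,e_1\rangle)$, where the $e_i$ are the coordinate vectors. Let $S_N\subset Q_N$ be the subspace of those $F$ with $y_0\in Y_F$. These are the tuples with no terms in $x_0^2$ or $x_0x_1$. Define
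$$B_N=\{F\in S_N\mid Y_F\text{ contains a negative curve through }y_0\}.$$
The Hilbert scheme has countably many components, so $B_N$ is a countable union of constructible sets. Let $r_N$ be the least codimension in $S_N$ of an irreducible locally closed subset contained in $B_N$, with $r_N=\infty$ if $B_N$ is empty.

The next lemma is a version of [RY, Theorem 2.3] with a marked tangent direction.

**Lemma 2.4.** *One has $r_{N+1}\le r_N$, and the inequality is strict if $0<r_N<c$.*

*Proof.* We may assume that $B_N$ is non-empty. Let $\rho:S_{N+1}\to S_N$ be restriction to the hyperplane $x_{N+1}=0$. Linear inclusions preserve $\xi$ and $h$, so $\rho^{-1}(B_N)\subset B_{N+1}$. This gives $r_{N+1}\le r_N$.

Suppose that equality holds. Choose an irreducible locally closed $B\subset B_N$ of codimension $r_N$, and let $R$ be the closure of $\rho^{-1}(B)$. Let $\mathbf G$ be the product of the subgroup of $GL_{N+2}$ fixing $e_0$ and $e_1$ with the group $GL_c$ acting on the equations. It is connected, acts linearly on $S_{N+1}$, and preserves $B_{N+1}$. So $\mathbf G\cdot\rho^{-1}(B)$ is an irreducible constructible subset of $B_{N+1}$. Since $r_{N+1}=r_N$, its closure is $R$. Therefore $R$ is $\mathbf G$-invariant.

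By construction, $R$ is stable under adding tuples divisible by $x_{N+1}$. By invariance, it is stable under adding tuples divisible by any one of $x_2,\dots,x_{N+1}$. These tuples span the kernel of the map
$$S_{N+1}\to\mathbf C^c,\qquad F\mapsto F(e_1).$$
Hence $R$ is the inverse image of a non-empty closed $GL_c$-invariant subset of $\mathbf C^c$. Such a subset is $\{0\}$ or $\mathbf C^c$, so $r_N$ is $c$ or $0$. ∎

*Proof of Theorem 2(b).* Apply Lemma 2.2 with $p=3n$, and use the resulting $\epsilon$ to define negative curves for all $N$. The incidence variety
$$\mathcal Y_N=\{(F,y)\mid y\in Y_F\}$$
is a $GL_{N+1}$-homogeneous vector bundle over $\mathbf P(\Omega^1_{\mathbf P^N})$ with fibre $S_N$.

We claim that $r_{3n+c}>0$. Otherwise, by homogeneity, $\mathcal Y_{3n+c}$ has a dense Zariski-open subset of pairs $(F,y)$ such that $y$ lies on a negative curve in $Y_F$. Negative curves then cover a dense subset of $Y_F$ for general $F$. This contradicts Lemma 2.2: when $\xi-\epsilon h$ is big, all negative curves lie in the support of one effective divisor.

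Since $c>2n$, Lemma 2.4 now gives $r_{n+c}\ge2n$. Indeed, if $r_{n+c}\le 2n-1$, then $r_N$ would reach $0$ within $2n-1$ steps.

By homogeneity again, the pairs $(F,y)\in\mathcal Y_{n+c}$ with $y$ on a negative curve in $Y_F$ lie in a countable union of subvarieties of codimension at least $2n$. But $\dim\mathcal Y_{n+c}=\dim Q_{n+c}+2n-1$, so none of these subvarieties dominates $Q_{n+c}$.

Thus $\xi-\epsilon h$ is nef on $\mathbf P(\Omega^1_{X_F})$ for very general $F$. Since $\xi+th$ is ample for $t\gg0$, the class $\xi$ is a positive combination of a nef class and an ample class, and hence is ample. Ampleness is an open condition in families, so the same holds for general $F$. ∎

## §3. Applications and Variants.

We first determine the dimensions in which the bound for embeddings is attained.

**Proposition 3.1.** *One has $e(1)=3$ and $e(2)=10$, while $e(n)>\binom{2n+1}n$ for $n\ge3$.*

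*Proof.* The first two values come from Theorem 1, plane cubics, and the abelian surfaces of degree $10$ in $\mathbf P^4$ of [HM].

Suppose that an embedded $X$ satisfies (NCB) and has degree $d=\binom{2n+1}n$. Lemma 1.2 with $m=1$ and $j=n$ forces $K_X\cdot h^{n-1}=0$. Since $K_X$ and $th-K_X$ are nef for $t\gg0$, it follows that $K_X^k\cdot h^{n-k}=0$ for all $k\ge1$.

The class $K_X^k$ is a combination, with strictly positive coefficients, of the Schur classes of $\Omega^1_X$ of weight $k$. Each of these has non-negative product with $h^{n-k}$, because $\Omega^1_X$ is nef [DPS, Theorem 2.5]. So all these products vanish, and Riemann–Roch gives $\chi(\mathcal O_X(1))=d/n!$.

Hence $n!$ divides $\binom{2n+1}n$. For $3\le n\le7$ the binomial coefficients are $35,\ 126,\ 462,\ 1716,\ 6435$, and divisibility fails. For $n\ge8$ it fails because $\binom{2n+1}n<n!$. ∎

Next, some ramification can be allowed in place of an embedding.

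**Corollary 3.2.** *Let $X$ be an $n$-fold satisfying (NCB), and let $\phi:X\to\mathbf P^r$ be a finite morphism whose ramification locus has dimension $<n-j$, where $1\le j\le n$. Then*
$$\int_Xc_1\big(\phi^*\mathcal O(1)\big)^n\ \ge\ \binom{n+j+1}{j}.$$

*Proof.* Compose $\phi$ with a general projection to $\mathbf P^n$, and apply (1.3) with $m=1$. ∎

The integer $m$ in Theorem 1 can also be bounded in terms of the canonical class.

**Corollary 3.3.** *Let $X$, $f$ and $L$ be as in Theorem 1. If $\tau\ge0$ is an integer such that $\tau L-K_X$ is nef, then*
$$\deg(f)\ \ge\ \frac1{n+1}\Big(1+\frac1{\sqrt{n+2+\tau}}\Big)^{2n}.$$

*Proof.* Since $L$ is ample and globally generated, $K_X+(n+2)L+P$ is very ample for every nef line bundle $P$. This follows from Kodaira vanishing and Castelnuovo–Mumford regularity, as in [L, Example 1.8.23]. Taking $P=\tau L-K_X$, we may apply Theorem 1 with $m=n+2+\tau$. ∎

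For $\tau\le7n$ and $n$ large, this exceeds $2^{[\sqrt n]}$.

**Remark 3.4.** We do not know whether $b(n)\ge C^n$ for some constant $C>1$. Theorem 2(a) shows that $C$ could be at most $4$. By Theorem 1, in any sequence of coverings of subexponential degree, the least $m$ for which $|mL|$ separates tangent vectors must tend to infinity. It would also be interesting to determine the exponential rate of growth of $e(n)$. We do not expect the constant $57$ to be optimal.
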